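\documentclass[11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Ch}{\mathbb C[[\hbar]]}
\newcommand{\LH}{(\!(\hbar)\!)}
\newcommand{\A}{\mathcal A^\hbar}
\newcommand{\Ac}{\mathcal A^\hbar_c}
\newcommand{\W}{\mathbb W}
\newcommand{\E}{\mathbf E}
\newcommand{\T}{\mathcal T}
\newcommand{\HL}{HC^{\lim}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\Str}{Str}
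\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}

\title{The equivariant algebraic index theorem for all cyclic cocycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $\Gamma$ be any discrete group acting on a formal deformation of a symplectic manifold. We compute the pairing of the $K$-theory of the crossed product with every $\hbar$-adically continuous cyclic cocycle. A conjugacy class of finite order contributes a fixed point formula in the equivariant cohomology of its centralizer. A class of infinite order contributes nothing. No properness, invariant metric or nondegeneracy of fixed points is assumed. The theorem of Gorokhovsky, de Kleijn and Nest is the part of the identity term that comes from group cohomology.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

An index theorem evaluates a pairing between $K$-theory and a dual theory in terms of principal symbols. Consider finite sums $\sum P_\gamma\pi(\gamma)$, where the $P_\gamma$ are pseudodifferential operators and $\pi$ represents a discrete group $\Gamma$ by Fourier integral operators. Their complete symbols lie in a crossed product $\A\rtimes\Gamma$, where $\A$ deforms the functions on a symplectic manifold $M$. The dual theory is cyclic cohomology. It splits over the conjugacy classes of $\Gamma$, and even the operator trace has components away from the identity. A full index formula must account for all the classes. The following cases have been studied.

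\medskip\noindent{\it $\Gamma$ is trivial.}
This is the algebraic index theorem of Fedosov and of Nest and Tsygan \cite{F1,NT,BNT}.

\medskip\noindent{\it The action is proper.}
Only elements of finite order have fixed points, and there is an invariant connection. The formula is due to Fedosov \cite{F2} for finite groups and to Pflaum, Posthuma and Tang \cite{PPT1,PPT2} for orbifolds. See also \cite{LY}.

\medskip\noindent{\it The action preserves a metric.}
Trace densities are constructed in \cite{PPT3}, for Riemannian \'etale groupoids. The general index problem is posed there, and is solved for proper groupoids and for an example on a torus.

\medskip\noindent{\it The action is arbitrary.}
Gorokhovsky, de Kleijn and Nest \cite{GKN} compute the pairing with the cocycles $\Tr_\xi$, $\xi\in H^\bullet(\Gamma)$, which are supported at the identity. For groups of quantized canonical transformations, Savin and Schrohe \cite{SS} identify the analytic index at an element of finite order with an algebraic index. They eliminate the elements of infinite order under a hypothesis on $\Gamma$.

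\medskip\noindent{\it $M$ is a point.}
That the traces at elements of infinite order vanish on $K_0(\C\Gamma)$ is the Bass trace conjecture. It was recently proved in \cite{O1}, and an $\ell^1$ version in \cite{O2}.

\medskip

We treat all groups, all actions and all conjugacy classes. Throughout, $\A=(C^\infty(M)[[\hbar]],\star)$ is a deformation of $(M,\omega)$ by bidifferential operators, with $[f,g]=i\hbar\{f,g\}+O(\hbar^2)$. Here $\{\xi,x\}=1$ for $\omega=d\xi\wedge dx$. The ideal of series with compactly supported coefficients is $\Ac$. Each element of $\Gamma$ acts by a $\Ch$-linear automorphism which is a symplectomorphism composed with a series $1+\hbar D_1+\cdots$ of differential operators. We write $J=\Ac\rtimes\Gamma$ for the algebraic crossed product, and $\sigma\colon J\to C_c^\infty(M)\rtimes\Gamma$ for reduction modulo $\hbar$.

\begin{definition}\label{def:cocycle}
Let $\widehat C(J)$ be the $(b,B)$-complex of $J$, with the $(n+1)$-st tensor power of $J$ replaced by
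\[
\Big(\bigoplus_{\Gamma^{n+1}}C_c^\infty(M^{n+1})\Big)[[\hbar]].
\]
A \emph{cyclic cochain} is a $\Ch$-linear functional on the associated cyclic complex with values in $\hbar^{-k}\Ch$ for some $k$. We denote the resulting cohomology by $HC^n(J)$, and its part supported on the conjugacy class of $\gamma$ by $HC^n(J)_{[\gamma]}$.
\end{definition}

This covers every cocycle which is a Laurent series in $\hbar$ with distributions as coefficients. No growth condition in the group variables is imposed.

\subsection{The main result}
Let $\gamma$ have finite order and let $Z_\gamma$ be its centralizer. The fixed point set $M^\gamma$ is a symplectic submanifold, with normal bundle $N$. We write $H^\bullet_{Z_\gamma}(M^\gamma)$ and $H_\bullet^{Z_\gamma}(M^\gamma)$ for the complex cohomology and homology of the Borel construction. Define the equivariant class
\begin{equation}\label{eq:T}
\T_\gamma=e^{\theta_\Gamma}\,
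\det{}_{TM^\gamma}^{1/2}\Big(\frac{R/2}{\sinh(R/2)}\Big)\,
\det{}_{N}^{1/2}\Big(\frac{1-\gamma}{1-\gamma e^{-R}}\Big).
\end{equation}
Here $\theta_\Gamma=\omega/i\hbar+\cdots$ is the equivariant characteristic class of the deformation from \cite{GKN}, restricted to $M^\gamma$. The other two factors are characteristic classes of bundles over the Borel construction, written in terms of a curvature $R$, without factors $2\pi i$. Both have constant term $1$, and the first is the equivariant $\hat A$-class. Let
\[
\ch_\gamma\colon K_i(C_c^\infty(M)\rtimes\Gamma)\longrightarrow\prod_{k\equiv i\ (2)}H_k^{Z_\gamma}(M^\gamma)
\]
be the classical Chern character at $\gamma$, recalled in Appendix \ref{app:cross}.

\begin{theorem}\label{main}
Let $\Gamma$ be any discrete group acting on $\A$. Let $x\in K_i(J)$ with $i\in\{0,1\}$, and let $n\geq0$ have the parity of $i$.
\begin{enumerate}
\item If $\gamma$ has infinite order, then $\langle\tau,x\rangle=0$ for every $\tau\in HC^n(J)_{[\gamma]}$.
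\item If $\gamma$ has finite order, there is a canonical isomorphism
\[
\bigoplus_{j\geq0}H^{n-2j}_{Z_\gamma}(M^\gamma)\LH\longrightarrow HC^n(J)_{[\gamma]},\qquad\alpha\mapsto\tau_{\gamma,\alpha},
\]
and $\langle\tau_{\gamma,\alpha},x\rangle=\langle\alpha\,\T_\gamma,\ch_\gamma(\sigma x)\rangle$.
\end{enumerate}
Consequently, if $\tau\in HC^n(J)$ has components $\tau_{\gamma,\alpha_\gamma}$ at the classes of finite order, then
\begin{equation}\label{eq:main}
\langle\tau,x\rangle=\sum_{[\gamma]\text{ of finite order}}\big\langle\alpha_\gamma\,\T_\gamma,\ \ch_\gamma(\sigma x)\big\rangle ,
\end{equation}
and only finitely many terms are nonzero.
\end{theorem}

For $\gamma=e$ and $\alpha$ pulled back from $B\Gamma$ this is the theorem of \cite{GKN}; see Example \ref{ex:GKN}. For transformation groupoids it solves the index problem of \cite{PPT3}, without the invariant metric. The fixed point sets of elements of infinite order may be arbitrarily singular. The proof also shows that $\T_\gamma$ vanishes in degrees above $\dim M^\gamma$. We do not treat general \'etale groupoids, or completions of $J$ in the group variable.

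\subsection{Structure of the article}\mbox{}

\medskip\noindent{\bf Section \ref{s2}} proves a local index theorem for flat bundles of Weyl algebras with an automorphism of finite order. As in \cite{BNT,FFS}, the problem is to find the class of the cycle $1$. We compute it with the Chern character of a curved algebra and a Koszul element in the style of \cite{MQ}.

\medskip\noindent{\bf Section \ref{s3}} constructs the cocycles $\tau_{\gamma,\alpha}$ without an invariant connection. It shows that there are no others at $\gamma$, and identifies the class $\T_\gamma$.

\medskip\noindent{\bf Section \ref{s4}} proves the vanishing at elements of infinite order, for any $\Gamma$-graded algebra and in every degree. The case of $\C\Gamma$ in degree zero is the theorem of \cite{O1}. The plan is to pass to a high degree by periodicity and to show that cycles made of short simplices bound there. To our knowledge this plan is due to \cite{O1}, and we claim no priority for it or for Proposition \ref{short}. We give a complete proof, using the separating filtrations of Papasoglu \cite{Pa}, as developed in \cite{Na,Al}, together with an invariant measure, as in \cite{BS}.

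\medskip\noindent{\bf Section \ref{s5}} compares the trace density with the principal symbol and completes the proof.

\medskip\noindent The appendix fixes conventions and recalls standard facts about cyclic homology.

\section{Local index theorem}\label{s2}

\subsection{The twisted complex of the Weyl algebra}
Let $V$ be a real symplectic vector space and $\gamma$ a symplectic automorphism of finite order. Write $V=T\oplus N$, where $T=V^\gamma$ has dimension $2d$ and $N$ is its symplectic complement. Let $\W$ be the formal Weyl algebra generated by $V$ over $\Ch$.

Choose a $\gamma$-invariant compatible complex structure, and let $U$ be the group of unitary maps commuting with $\gamma$. We embed its Lie algebra $\mathfrak u$ in $\hbar^{-1}\W$ by Weyl ordered quadratic elements, so that $\ad\zeta=\zeta$ on $V$.

Let $\mathsf C=C(\W,\gamma)$ be the normalized twisted mixed complex (Appendix \ref{app:cross}), with completed tensor products over $\Ch$. Its quotient
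\[
\mathsf Q=\mathsf C/(\mathsf C_{>2d}+b\,\mathsf C_{2d+1})
\]
is a mixed complex in degrees $0,\dots,2d$. Choose a symplectic basis $\xi_j,x_j$ of $T$, with $[\xi_j,x_j]=i\hbar$. Set
\[
\varphi=1\otimes\Alt(\xi_1\otimes x_1\otimes\dots\otimes\xi_d\otimes x_d),\qquad\nu=(i/\hbar)^d\varphi,
\]
where $\Alt$ is the signed sum over all permutations.

\begin{lemma}\label{weyl}\leavevmode
\begin{enumerate}
\item For the differential $b$, the map $\mathsf C\to\mathsf Q$ is a homotopy equivalence, the cycles in $\mathsf Q_{2d}$ form the free module $\Ch\varphi$, and $\hbar$ is null-homotopic on the cone of $\Ch\varphi\to\mathsf Q$. The homotopies can be chosen continuous, $\Ch$-linear and $U$-equivariant.
\item In $(\mathsf Q[\hbar^{-1}][u],b+uB)$ the cycle $1$ is homologous to $u^d\nu$.
\item Continuous $\Ch$-linear automorphisms of $\W$ commuting with $\gamma$ fix $\nu\in\mathsf Q[\hbar^{-1}]$. Derivations with the same properties annihilate it.
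\end{enumerate}
\end{lemma}

\begin{proof}
(1) Give $V$ weight $1$ and $\hbar$ weight $2$. The complexes are products of finite-dimensional weight spaces, so we may work with polynomials. The Koszul bimodule resolution shows that antisymmetrization is a homotopy equivalence onto $(\mathsf C,b)$ from the $\gamma$-invariants of $\W\otimes\Lambda V$. The differential of the latter is induced by $a\otimes v\mapsto av-\gamma^{-1}(v)a$.

This complex is the tensor product of those for $T$ and $N$. Modulo $\hbar$, the one for $N$ is the Koszul complex of a regular sequence, since $1-\gamma^{-1}$ is invertible on $N$. It is therefore homotopy equivalent to $\C[\hbar]\cdot1$. Symplectic duality identifies the one for $T$ with the de Rham complex $(\Omega^{2d-\bullet}[\hbar],\hbar d)$, and $\varphi$ corresponds to a nonzero constant. Now use the Poincar\'e lemma and average the homotopies over $U$.

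(2) Put $\eta_k=\sum_{|I|=k}\Alt\bigotimes_{j\in I}(\xi_j\otimes x_j)$ and $\varphi_k=1\otimes\eta_k$, with $\varphi_0=1$. In the normalized complex only the first and last faces of $\eta_k$ survive. This gives
\[
b\eta_k=2i\hbar(d-k+1)\varphi_{k-1},\qquad B\eta_k=2k\varphi_k.
\]
Using these relations for $k=1,\dots,d$, we get $\varphi_0\sim(iu/\hbar)^d\varphi_d$.

(3) By (1), these maps preserve the line spanned by $\nu$, and $u^d\nu$ is not a boundary. They fix, respectively annihilate, the chain $1$. Apply (2).
\end{proof}

\begin{remark}\label{hkr}
Let $\mathbb O=\W/\hbar\W$, and let $\hat\Omega$ be the de Rham complex of $\C[[T]]$. Restriction to the fixed subspace, followed by $f_0\otimes\dots\otimes f_k\mapsto\frac1{k!}f_0\,\hat df_1\cdots\hat df_k$, is a map of mixed complexes
\[
HKR\colon C(\mathbb O,\gamma)\to(\hat\Omega,0,\hat d).
\]
The same Koszul argument shows that it is a $U$-equivariant homotopy equivalence for $b$. This remains true for the commutative $\C$-algebra $\mathbb O[\hbar]$, with $\hbar$ as one more fixed variable.
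\end{remark}

\subsection{The Chern character of a curved algebra}
In the rest of this section degrees are cohomological, so $u$ has degree $2$. Let $\Omega$ be a commutative differential graded algebra. A \emph{curved algebra} over $\Omega$ is a graded $\Omega$-algebra $\mathcal A$ with a degree one derivation $\nabla$ extending $d$ and an element $R\in\mathcal A^2$, such that $\nabla^2=\ad R$ and $\nabla R=0$.

On normalized Hochschild chains over $\Omega$, let $L_x$ be the action of $\ad x$, and put
\[
\iota_x(a_0\otimes\dots\otimes a_n)=\sum_{k=0}^n(-1)^ka_0\otimes\dots\otimes a_k\otimes x\otimes a_{k+1}\otimes\dots\otimes a_n.
\]
We write formulas for even elements and extend them by the Koszul rule. Direct expansion gives the graded commutators
\begin{equation}\label{eq:cartan}
[b,\iota_x]=-L_x,\quad[B,\iota_x]=[\iota_x,\iota_y]=0,\quad[L_x,\iota_y]=\iota_{[x,y]},\quad[\nabla,\iota_x]=\iota_{\nabla x}.
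\end{equation}
So $\partial_{\nabla,R}=b+uB+\nabla+\iota_R$ is a differential. For $a\in\mathcal A^1$ put $\nabla_a=\nabla+\ad a$ and $R_a=R+\nabla a+a^2$. Then \eqref{eq:cartan} gives the usual change of connection formula (compare \cite{PP}):
\begin{equation}\label{eq:change}
e^{-\iota_a}\,\partial_{\nabla,R}\,e^{\iota_a}=\partial_{\nabla_a,R_a}.
\end{equation}
For $\gamma$-invariant elements of $\W$ the same relations hold on $\mathsf C$. They descend to $\mathsf Q$, where $\iota_x\nu=0$.

Consider the algebra $\C[r]$, with $\deg r=2$. Grade its chains by the total power of $r$, which we call the weight. In weight $w>0$ the Hochschild homology is spanned by $r^w$ and $B(r^w)$, so $b+uB$ is acyclic once $u$ is inverted. The operator $\iota_r$ raises the weight by one. By induction on the weight there is a cycle of degree zero
\[
\kappa(r)=1+\kappa_1+\kappa_2+\cdots
\]
for $b+uB+\iota_r$. Moreover, any cycle is determined up to a boundary by its term of weight zero.

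Let $f(r)$ be the part of $\kappa$ of length zero. Applying $HKR$ to the cycle condition in length one gives $uf'+f=0$, so $f=e^{-r/u}$. If $c$ is a scalar formal variable of degree two, then $\iota_c=0$. Hence
\begin{equation}\label{eq:shift}
\kappa(c)=e^{-c/u},\qquad\kappa(r+c)\sim e^{-c/u}\kappa(r).
\end{equation}

\begin{lemma}\label{transgress}
Suppose that $R$, $\nabla a$ and $a^2$ lie in $I\mathcal A$, where $I$ is a differential ideal of $\Omega$. Invert $u$, and complete the chains with respect to $I$ and to their length. Then $\kappa(R)$ and $e^{\iota_a}\kappa(R_a)$ are homologous $\partial_{\nabla,R}$-cycles.
\end{lemma}

\begin{proof}
Since $\nabla R=0$, the chain $\kappa(R)$ is a cycle. Extend scalars to $\Omega[t,dt]$ and change the connection $\nabla+d_t$ by $ta$. The new curvature is $R_{ta}=R+dt\,a+t\nabla a+t^2a^2$. The series $\kappa(R_{ta})$ converges because $dt^2=0$. By \eqref{eq:change}, $e^{\iota_{ta}}\kappa(R_{ta})$ is a cycle for $\partial_{\nabla,R}+d_t$. Integrate its $dt$-component over $[0,1]$.
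\end{proof}

\subsection{The characteristic series}
For $\zeta\in\mathfrak u$ put
\[
F(\zeta)=\det{}_T^{1/2}\Big(\frac{\zeta/2}{\sinh(\zeta/2)}\Big)\det{}_N^{1/2}\Big(\frac{1-\gamma}{1-\gamma e^{-\zeta}}\Big).
\]
The \emph{Cartan complex} consists of the $U$-equivariant formal power series in $\zeta$ with values in $\mathsf Q[\hbar^{-1}][u^{\pm1}]$. Its differential is $b+uB+\iota_\zeta$, and linear functions of $\zeta$ have degree two.

\begin{proposition}\label{series}
In the Cartan complex, $\kappa(\zeta)\sim F(\zeta/u)\,u^d\nu$.
\end{proposition}

\begin{proof}
The multiples of $\nu$ form a subcomplex with zero differential. Filtering by polynomial degree and using Lemma \ref{weyl}(1), we see that its inclusion is a quasi-isomorphism. The same holds with $[u]$ in place of $[u^{\pm1}]$, and with a maximal torus in place of $U$. By homogeneity, $\kappa(\zeta)\sim G(\zeta/u)u^d\nu$ for a unique invariant series $G$ over $\C\LH$. Lemma \ref{weyl}(2) gives $G(0)=1$. It suffices to find $G$ on the torus.

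Choose linear generators $z_j,\bar z_j$ of $\W[\hbar^{-1}]$ which are weight vectors, with
\[
[\bar z_j,z_k]=\delta_{jk},\qquad[z_j,z_k]=[\bar z_j,\bar z_k]=0,\qquad\gamma z_j=\lambda_jz_j,
\]
and $\lambda_j=1$ exactly for $j\leq d$. Then $\zeta=\sum y_jH_j$, where $H_j=z_j\bar z_j+\frac12=\bar z_jz_j-\frac12$.

Let $\mathsf S$ be the exterior algebra with one generator of degree one for each $j$. Let $\varepsilon_j$ and $\varepsilon_j^*$ be exterior multiplication and contraction, and put $n_j=\varepsilon_j\varepsilon_j^*$. Define
\[
\zeta'=\zeta+\sum_jy_j(n_j-\tfrac12),\qquad q=\sum_j(\bar z_j\varepsilon_j-y_jz_j\varepsilon_j^*),\qquad\gamma_{\mathsf S}=\prod_j\lambda_j^{n_j}.
\]
Then $q^2=-\zeta'$. Let $\mathcal A$ be the commutant of the elements $H_j+n_j$ in $\End\mathsf S\otimes\W[\hbar^{-1}]$, with scalars extended to $\C[[y]]$. It contains $q$, has $\zeta'$ in its centre, and is fixed pointwise by $\operatorname{Ad}\gamma_{\mathsf S}\otimes\gamma$. Apply Lemma \ref{transgress} to $(\mathcal A,0,\zeta')$ with $a=q$. The new curvature is zero, so
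\begin{equation}\label{eq:koszul}
\kappa(\zeta')\sim e^{\iota_q}(1).
\end{equation}

The generalized supertrace
\[
\Str(m_0a_0\otimes\dots\otimes m_ka_k)=\pm\str(\gamma_{\mathsf S}m_0\cdots m_k)\,a_0\otimes\dots\otimes a_k
\]
maps chains of $\mathcal A$ to the Cartan complex of the torus. It commutes with $b$ and $B$. It takes $\iota_{\zeta'}$ to $\iota_\zeta$, because inserting $\zeta'-\zeta$ produces degenerate chains of $\W$. The element $\zeta'$ is diagonal in the monomial basis of $\mathsf S$. So \eqref{eq:shift} gives
\[
\Str\kappa(\zeta')\sim P(y/u)\,\kappa(\zeta),\qquad P(y)=\prod_j\big(e^{y_j/2}-\lambda_je^{-y_j/2}\big).
\]

The right side of \eqref{eq:koszul} has no negative powers of $u$. Hence neither has $(PG)(y/u)\,u^d$, which means that $PG$ is a polynomial of degree at most $d$. But $P$ is $y_1\cdots y_d$ times a unit. So $PG$ is a constant multiple of $y_1\cdots y_d$. Since $G(0)=1$,
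\[
G=\prod_{j\leq d}\frac{y_j/2}{\sinh(y_j/2)}\prod_{j>d}\frac{1-\lambda_j}{e^{y_j/2}-\lambda_je^{-y_j/2}}.
\]
This equals $F$, because $(1-\lambda e^{-y})(1-\lambda^{-1}e^y)=-\lambda^{-1}(e^{y/2}-\lambda e^{-y/2})^2$.
\end{proof}

\subsection{Flat Weyl bundles}
A \emph{flat Weyl bundle} over a manifold $Y$ is a bundle $\mathcal W$ with fibre $\W$, associated to a principal $U$-bundle, together with a flat connection $D$ by derivations commuting with $\gamma$. Let $\mathcal C$ and $\mathcal Q$ be the bundles with fibres $\mathsf C$ and $\mathsf Q$.

Choose a $U$-connection $\nabla$, with curvature $R\in\Omega^2(Y;\hbar^{-1}\mathcal W)$. Then $D=\nabla+\ad a$ for a unique $a\in\Omega^1(Y;\hbar^{-1}\mathcal W)$ whose Weyl symbol vanishes at the origin. By uniqueness, $a$ is $\gamma$-invariant. Since $D$ is flat, the \emph{Weyl curvature} $\theta=R+\nabla a+a^2$ is a closed scalar form.

\begin{theorem}[Local Index Theorem]\label{local}
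In the complex $\Omega(Y;\mathcal Q)[\hbar^{-1}][u^{\pm1}]$ with differential $b+uB+D$,
\[
1\sim e^{\theta/u}F(R/u)\,u^d\nu.
\]
\end{theorem}

\begin{proof}
The differential is $\partial_{D,\theta}$, because $\iota_\theta=0$. Apply Lemma \ref{transgress} to the algebra of $\gamma$-invariant $\mathcal W[\hbar^{-1}]$-valued forms, with $I$ the forms of positive degree. By \eqref{eq:shift} we get $e^{\iota_a}(e^{-\theta/u})\sim\kappa(R)$.

Since $\nabla R=0$, substituting $R$ for $\zeta$ is a chain map from the Cartan complex to the complex with differential $\partial_{\nabla,R}$. So $\kappa(R)\sim F(R/u)u^d\nu$ by Proposition \ref{series}. Now apply $e^{\theta/u}e^{-\iota_a}$, using \eqref{eq:change} and $\iota_a\nu=0$.
\end{proof}

\section{Equivariant trace density}\label{s3}

Fix $\gamma\in\Gamma$ of finite order and put $Z=Z_\gamma$ and $X=M^\gamma$. The components of $X$ of a given dimension form a $Z$-invariant set. We write as if $X$ had constant dimension $2d$. In general one takes the direct sum over $d$ of the complexes on $X$ below.

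\subsection{Jets along the fixed point set}
Let $\mathcal W\to X$ be the bundle of infinite jets of elements of $\A$ at the points of $X$. It is a $Z$-equivariant bundle of algebras, and $\gamma$ acts on its fibres. Its canonical flat connection $D$, for which the jets of functions are horizontal, is $Z$-invariant.

A \emph{test manifold} is a manifold $Y$ with a principal $Z$-bundle $\tilde Y\to Y$ and a smooth equivariant map $f\colon\tilde Y\to X$. The manifold $X$ is itself an example, with the trivial $Z$-bundle.

\begin{lemma}\label{linearize}
On each component of a test manifold, $f^*\mathcal W/Z$ has the structure of a flat Weyl bundle, generated by $f^*T^*M/Z$.
\end{lemma}

\begin{proof}
Filter $\mathcal W_m$ by the powers of its maximal ideal. The associated graded algebra is the Weyl algebra of $T_m^*M$. The isomorphisms from its completion to $\mathcal W_m$ that induce the identity on associated graded algebras form a torsor under a pro-unipotent group. These torsors have smooth local sections \cite{F1,NT}.

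Over $Y$ we thus obtain a tower of affine bundles, on which $\gamma$ acts fibrewise. At each stage a section exists, and averaging over $\langle\gamma\rangle$ makes it invariant. Finally, choose a $\gamma$-invariant compatible complex structure on $f^*T^*M/Z$.
\end{proof}

The class $\theta_\Gamma$ of \cite{GKN} is the Weyl curvature of a Fedosov connection over the Borel construction. So its pullback to a test manifold is the class of the form $\theta$ above.

The bundles $\mathcal C$ and $\mathcal Q$ over $X$ are defined intrinsically by $(\mathcal W,\gamma)$. They are therefore flat and $Z$-equivariant. By Lemma \ref{weyl}(3), $\varphi$ and $\nu$ are invariant horizontal sections of $\mathcal Q[\hbar^{-1}]$.

For a flat equivariant bundle $\mathcal L$ of mixed complexes, define the mixed complexes
\[
\E_\bullet(\mathcal L)=C_\bullet\big(Z;\Omega_c^{-\bullet}(X;\mathcal L)\big),\qquad\E^\bullet(\mathcal L)=C^\bullet\big(Z;\Omega^\bullet(X;\mathcal L)\big).
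\]
The group differential and $D$ are added to $b$. For a bundle of $\Ch$-modules we take $\E_\bullet(\mathcal L)=\varprojlim_w\E_\bullet(\mathcal L/\hbar^w)$. We invert $\hbar$ only after forming these complexes.

The cohomology of $\E^\bullet(\C)$ is $H_Z^\bullet(X)$. By Poincar\'e duality, the homology of $\E_\bullet(\C)$ is $H^Z_{\bullet+2d}(X)$. The cap product $\E^\bullet(\mathcal L)\otimes\E_\bullet(\C)\to\E_\bullet(\mathcal L)$ is natural in $\mathcal L$.

\begin{lemma}\label{line}
The map $\E_\bullet(\mathcal C)\to\E_\bullet(\mathcal Q)$ is a quasi-isomorphism. For $\E=\E_\bullet$ or $\E^\bullet$, the map
\[
\E(\Ch\varphi)[\hbar^{-1}][u]\longrightarrow\E(\mathcal Q)[\hbar^{-1}][u]
\]
is a $\C\LH[u]$-linear homotopy equivalence. Its inverse and homotopies have bounded denominators in $\hbar$.
\end{lemma}

\begin{proof}
By Lemma \ref{linearize}, the homotopies of Lemma \ref{weyl}(1) define bundle maps over $X$. They need not be flat or invariant. Filter $\E_\bullet$ by group degree and form degree. This filtration is finite in each total degree, which proves the first claim.

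On the cone of the second map we have an operator $h$ with $[b,h]=1$. It has a simple pole in $\hbar$ and raises the length of chains by one. The total differential $\partial$ is the sum of $b$ and of terms that do not lower the length. So $[\partial,h]-1$ raises the length, and it is nilpotent because $\mathcal Q$ is bounded. Therefore $h[\partial,h]^{-1}$ is a contraction.
\end{proof}

\subsection{The cocycles $\tau_{\gamma,\alpha}$}
Taking jets of all tensor factors gives a map of $\hbar$-adically completed mixed complexes
\[
j^\infty\colon C_\bullet\big(Z;\widehat C(\Ac,\gamma)\big)\longrightarrow\E_\bullet(\mathcal C).
\]

\begin{lemma}\label{jets}
The map $j^\infty$ is a quasi-isomorphism.
\end{lemma}

\begin{proof}
Both sides are complete and torsion-free, so we may reduce modulo $\hbar$. We may then omit $Z$. By Remark \ref{hkr}, the target is quasi-isomorphic to $(\Omega_c(X;\hat\Omega),D)$, where $\hat\Omega^k$ is now the bundle of jets of $k$-forms on $X$. By the formal Poincar\'e lemma, $(\Omega_c(X;\hat\Omega^k),D)$ is a resolution of $\Omega_c^k(X)$. So $j^\infty$ is identified with
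\[
HKR\colon\big(C(C_c^\infty(M),\gamma),b\big)\longrightarrow\big(\Omega_c^\bullet(X),0\big).
\]
For a diffeomorphism of finite order and completed tensor products, this map is a quasi-isomorphism \cite{BN,Cr}.
\end{proof}

Combining Lemmas \ref{cross}, \ref{jets} and \ref{line}, we obtain canonical equivalences
\[
\widehat C(J)_{[\gamma]}[\hbar^{-1}]\simeq\E_\bullet(\mathcal C)[\hbar^{-1}]\simeq\E_\bullet(\C)\LH\,\nu.
\]
On the last complex $B=0$. The induced map
\[
\chi_\gamma\colon HC_n\big(\widehat C(J)\big)_{[\gamma]}\cong HC_n(\E_\bullet(\mathcal C))\longrightarrow\bigoplus_{j\geq0}H^Z_{n-2j}(X)\LH
\]
is the \emph{trace density} at $\gamma$. It has bounded denominators.

\begin{proposition}\label{classify}
The transpose of these equivalences is an isomorphism
\[
\bigoplus_{j\geq0}H_Z^{n-2j}(X)\LH\longrightarrow HC^n(J)_{[\gamma]},\qquad\alpha\mapsto\tau_{\gamma,\alpha},
\]
and $\langle\tau_{\gamma,\alpha},a\rangle=\langle\alpha,\chi_\gamma(a)\rangle$.
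\end{proposition}

\begin{proof}
The functor $\operatorname{Hom}_{\Ch}(-,\Ch)$ preserves quasi-isomorphisms between complexes of complete torsion-free modules, as one sees modulo $\hbar$. The remaining step is a homotopy equivalence with bounded denominators, so it also dualizes. Finally, $H_Z^k(X)$ is the dual of $H_k^Z(X)$.
\end{proof}

\subsection{The class of the unit}
The section $1$ is a cycle in $\E^\bullet(\mathcal Q)[\hbar^{-1}][u]$. By Lemma \ref{line} there are unique classes $c_j\in H_Z^{2j}(X)\LH$ such that
\begin{equation}\label{eq:unit}
1\sim\sum_{j=0}^dc_j\,u^{d-j}\nu.
\end{equation}

\begin{proposition}\label{unit}
We have $\sum_{j=0}^dc_j=\T_\gamma$. In particular, $\T_\gamma$ vanishes in degrees above $2d$.
\end{proposition}

\begin{proof}
Let $Y$ be a test manifold. Both the pullback of \eqref{eq:unit} and the relation of Theorem \ref{local} hold in
\[
C^\bullet\big(Z;\Omega(\tilde Y;f^*\mathcal Q)\big)[\hbar^{-1}][u^{\pm1}].
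\]
By the proof of Lemma \ref{line}, this complex has cohomology $H^\bullet(Y)\LH[u^{\pm1}]\nu$. So $\sum c_j$ pulls back to $e^\theta F(R)$. Identifying $T^*M$ with $TM$ by $\omega$, we recognize the pullback of $\T_\gamma$.

Every homology class of $EZ\times_ZX$ is carried by a finite complex, which is homotopy equivalent to an open set $Y$ in a Euclidean space. After a homotopy, a map $Y\to EZ\times_ZX$ comes from a test manifold. So test manifolds detect cohomology classes.
\end{proof}

\section{Pairing at the elements of infinite order}\label{s4}

\subsection{Cycles made of short simplices}
For a set $\mathcal V$, let $\Lambda_\bullet(\mathcal V)$ be the oriented chain complex over $\C$ of the full simplex on $\mathcal V$. Simplices with a repeated vertex are zero. If a group $G$ acts freely on $\mathcal V$, the stabilizers of simplices are finite. So $\Lambda_\bullet(\mathcal V)$ is a projective resolution of $\C$ over $\C G$.

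\begin{proposition}\label{short}
Let $G$ act on a connected graph of valence at most $\Delta$, freely on its vertex set $\mathcal V$. Let $L\geq1$ be an integer, and let $q>9L^2(2\Delta+2)^{8L}$. Suppose that a cycle $z\in\Lambda_q(\mathcal V)_G$ is a combination of simplices $(v_0,\dots,v_q)$ with
\[
\sum_{i=1}^q\dist(v_{i-1},v_i)\leq Lq.
\]
Then $z$ is a boundary.
\end{proposition}

\begin{proof}
\emph{Step 1: volumes.}
Put $\ell=Lq$. Let $\mathcal S$ be the set of $G$-translates of the finitely many ordered simplices in $z$. We may assume that each has distinct vertices. The group $G$ acts freely on $\mathcal S$, and the simplicial complex $P$ spanned by $\mathcal S$ is locally finite.

For $v\in\mathcal V$, let $f_v\colon P\to\mathbb R$ be affine on simplices and equal to $\dist(v,\cdot)$ on vertices. Then $f_v\leq\ell$ on every simplex containing $v$. Let $\mathcal S_v$ be the set of $s\in\mathcal S$ that meet $\{f_v\leq\ell+q\}$. Such an $s$ is specified by a first vertex within distance $3\ell$ of $v$, a walk of length at most $\ell$, and a set of marked times. Hence
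\[
|\mathcal S_v|\leq(2\Delta+2)^{4\ell}.
\]
Each $s$ belongs to $\mathcal S_v$ for only finitely many $v$.

Let $s=(v_0,\dots,v_q)\in\mathcal S$ have barycentric coordinates $t_i$, and put $\ell_i=\dist(v_{i-1},v_i)$. Give $s$ the Euclidean structure with orthonormal coordinates $\ell_i(t_i+\dots+t_q)$, $1\leq i\leq q$. Its volume is $\prod\ell_i/q!\leq L^q/q!$. Every partial derivative of $f_v$ has absolute value at most one, so $f_v$ is $\sqrt q$-Lipschitz on $s$.

Let $\mathcal H_s^j$ be $j$-dimensional Hausdorff measure on $s$, and put $\vol_j(Y)=\sum_{s\in\mathcal S}\mathcal H_s^j(Y\cap s)$. The Euclidean structures need not agree on common faces. We have
\begin{equation}\label{eq:ball}
\vol_q\{f_v\leq\ell+q\}\leq(2\Delta+2)^{4Lq}L^q/q!.
\end{equation}

\emph{Step 2: labellings.}
We construct random closed sets $P=Y_q\supset Y_{q-1}\supset\dots\supset Y_0$, with a $G$-invariant joint law, such that almost surely
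\begin{equation}\label{eq:step}
\vol_{j-1}\big(Y_{j-1}\cap\{f_v\leq\ell+j-1\}\big)\leq\sqrt q\,\vol_j\big(Y_j\cap\{f_v\leq\ell+j\}\big)
\end{equation}
for all $v$ and $1\leq j\leq q$.

The data at stage $j$ are an invariant locally finite subdivision $P_j$ of $P$ into convex cells, and a compact metrizable $G$-space $\Xi_j$ with an invariant probability measure $\mu_j$. The set $Y_j$ is a subcomplex of $P_j$ of dimension at most $j$. It depends equivariantly on a point of $\Xi_j$, and continuously for the product topology on sets of cells. We start with $P_q=P$ and $\Xi_q$ a point.

By the coarea inequality, for each $v$ there is $r_v\in(\ell+j-1,\ell+j)$ with
\begin{equation}\label{eq:coarea}
\vol_{j-1}\big(Y_j\cap\{f_v=r_v\}\big)\leq\sqrt q\,\vol_j\big(Y_j\cap\{f_v\leq\ell+j\}\big).
\end{equation}
Choose $r_v$ as a function of $v$ and of $Y_j\cap\bigcup\mathcal S_v$. Since $G$ acts freely on $\mathcal V$, this can be done equivariantly. For each $v$ only finitely many values of $r_v$ occur. Cut $P_j$ along all the corresponding level sets to obtain $P_{j-1}$. Put
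\[
B_v=Y_j\cap\{f_v\leq r_v\},\qquad S_v=Y_j\cap\{f_v=r_v\}.
\]

A \emph{labelling} is a map $\lambda\colon Y_j\to\mathcal V$ which is constant on the open cells of $P_{j-1}$ and satisfies $f_{\lambda(y)}(y)\leq\ell+q$. Each cell has finitely many possible labels. The \emph{jump set} $W(\lambda)$ consists of the points of $Y_j$ near which $\lambda$ is not constant. It is a subcomplex of $P_{j-1}$ of dimension at most $j-1$.

Let $\Xi_{j-1}$ be the compact space of pairs consisting of a point of $\Xi_j$ and a labelling. Its invariant probability measures lying over $\mu_j$ form a compact set. This set is not empty: give the vertices independent uniform marks in $[0,1]$, and label each point by the vertex of least mark in the smallest simplex of $P$ containing it. Choose $\mu_{j-1}$ in this set so as to minimize the expectation of the continuous function
\[
\sum_{s\in\mathcal S/G}\mathcal H_s^{j-1}(W(\lambda)\cap s),
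\]
where the sum runs over representatives of the finitely many orbits. Let $\lambda_j$ be the resulting random labelling, and set $Y_{j-1}=W(\lambda_j)$.

\emph{Step 3: minimality.}
Call $v$ \emph{bad} if $\vol_{j-1}(Y_{j-1}\cap B_v)>\vol_{j-1}(S_v)$. We claim that almost surely no vertex is bad.

Take new independent marks. Call $v$ \emph{active} if it is bad and its mark is smaller than that of every $w\neq v$ with $\mathcal S_w\cap\mathcal S_v\neq\emptyset$. The sets $B_v$ of active vertices are closed, disjoint and locally finite. Relabel each of them by its vertex $v$. The new labelling $\lambda'$ has an invariant law lying over $\mu_j$, and
\[
W(\lambda')\subset\Big(Y_{j-1}\setminus\bigcup_{v\text{ active}}B_v\Big)\cup\bigcup_{v\text{ active}}S_v.
\]
So the minimized quantity changes by at most $\sum_{s\in\mathcal S/G}\sum_{v\in\mathcal V}m(v,s)$, where
\[
m(v,s)=\mathbb E\Big[1_{v\text{ active}}\big(\mathcal H_s^{j-1}(S_v\cap s)-\mathcal H_s^{j-1}(Y_{j-1}\cap B_v\cap s)\big)\Big].
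\]
The function $m$ is invariant under the diagonal action and is supported on finitely many orbits. Both actions are free, so the double sum equals
\[
\sum_{v\in\mathcal V/G}\mathbb E\Big[1_{v\text{ active}}\big(\vol_{j-1}(S_v)-\vol_{j-1}(Y_{j-1}\cap B_v)\big)\Big].
\]
A vertex competes with finitely many others. So if it is bad with positive probability, it is active with positive probability, and this sum is negative. That contradicts minimality and proves the claim. Together with \eqref{eq:coarea}, the claim gives \eqref{eq:step}.

\emph{Step 4: conclusion.}
By \eqref{eq:step}, \eqref{eq:ball} and $q!\geq(q/3)^q$,
\[
\vol_0\big(Y_0\cap\{f_v\leq\ell\}\big)\leq\Big(\frac{3L(2\Delta+2)^{4L}}{\sqrt q}\Big)^q<1.
\]
The left side counts points, and the sets $\{f_v\leq\ell\}$ cover $P$. So $Y_0$ is almost surely empty.

Each open cell $\beta$ of $P_0$ therefore lies in $Y_j\setminus Y_{j-1}$ for exactly one $j\in\{1,\dots,q\}$. Send its barycentre to $\lambda_j(\beta)$. This defines a random simplicial map from the barycentric subdivision of $P_0$ to the full simplex on $\mathcal V$.

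A $q$-simplex of the subdivision is a flag of $q+1$ cells. Two of them, say $\beta<\beta'$, have the same index $j$. Since $\lambda_j$ is locally constant at the points of $\beta$, we have $\lambda_j(\beta)=\lambda_j(\beta')$. So the induced chain map is zero in degree $q$.

Precompose this chain map with subdivision and take its expectation. Each simplex has only finitely many possible images, so the expectation is defined. It is an equivariant chain map $C_\bullet(P)\to\Lambda_\bullet(\mathcal V)$ which preserves the augmentation and vanishes in degree $q$. The source is projective and the target is a resolution. Hence this map is equivariantly homotopic to the inclusion, and $z$ is a boundary.
\end{proof}

\subsection{Vanishing of the Chern character}

\begin{theorem}\label{vanish}
Let $\mathcal B=\bigoplus_{g\in\Gamma}\mathcal B_g$ be any $\Gamma$-graded complex algebra, and let $\gamma\in\Gamma$ have infinite order. For $x\in K_i(\mathcal B)$, $i=0,1$, and every $n$ of the parity of $i$, the component of $\ch_n(x)\in HC_n(\mathcal B)$ at $[\gamma]$ is zero.
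\end{theorem}

\begin{proof}
Adjoin a unit in degree $e$. Represent $x$ by idempotent matrices, or by an invertible matrix and its inverse. Their entries have homogeneous components with degrees in a finite symmetric set $\Sigma\ni e$. By naturality we may assume that $\Sigma$ generates $\Gamma$. Let $|g|$ be the word length.

Let $\mathcal N$ be the cyclic set of tuples $(g_0,\dots,g_p)$ whose product is conjugate to $\gamma$. Let $\mathcal N_{\leq\ell}$ be the cyclic subset defined by $\sum|g_k|\leq\ell$. We first show that
\begin{equation}\label{eq:zero}
HC_q(\C\mathcal N_{\leq2q})\longrightarrow HC_q(\C\mathcal N)\quad\text{is zero for all large }q.
\end{equation}

We use Burghelea's description of the target \cite{Bu}. Put $G=Z_\gamma/\langle\gamma\rangle$, and let $\tilde{\mathcal N}_p$ be the quotient of $\Gamma^{p+1}$ by the diagonal left action of $\langle\gamma\rangle$. Faces omit an entry, and $t(h_0,\dots,h_p)=(\gamma^{-1}h_p,h_0,\dots,h_{p-1})$. The group $G$ acts freely, and
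\[
(h_0,\dots,h_p)\mapsto(h_p^{-1}\gamma h_0,\ h_0^{-1}h_1,\ \dots,\ h_{p-1}^{-1}h_p)
\]
identifies the quotient with $\mathcal N$.

As a simplicial set, $\tilde{\mathcal N}$ has the homotopy type of a circle. The operator $B$ sends a vertex $h$ to the generating loop $(\gamma^{-1}h,h)$. By Connes' exact sequence, $HC_\bullet(\C\tilde{\mathcal N})$ is $\C$ in degree zero and vanishes otherwise. So Connes' complex $C^\lambda_\bullet(\tilde{\mathcal N})$ is a projective resolution of $\C$ over $\C G$.

Let $\mathcal V=\langle\gamma\rangle\backslash\Gamma$, with edges given by right multiplication by $\Sigma$. The evident map $C^\lambda_\bullet(\tilde{\mathcal N})\to\Lambda_\bullet(\mathcal V)$ is a map of projective resolutions. It therefore induces an isomorphism $HC_q(\C\mathcal N)\cong H_q(\Lambda_\bullet(\mathcal V)_G)$. Cycles in $\mathcal N_{\leq2q}$ go to cycles satisfying the hypothesis of Proposition \ref{short}, with $L=2$ and $\Delta=|\Sigma|$. This proves \eqref{eq:zero}.

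We now bring in the coefficients, by refining the module structure of \cite{Ni} so as to keep track of supports. Recall the following from \cite{Co}. For a cyclic vector space $\mathcal M$, the group $\Ext^k(\mathcal M,\C^\natural)$ in the category of cyclic vector spaces is dual to $HC_k(\mathcal M)$. The operator $S$ is induced by $\mathbf u\otimes1_{\mathcal M}$, where $\mathbf u$ generates $\Ext^2(\C^\natural,\C^\natural)$.

Take $m$ large. The augmentation $\epsilon\colon\C\mathcal N_{\leq4m}\to\C^\natural$ factors through $\C\mathcal N$. So $\mathbf u^m\circ\epsilon=0$, by \eqref{eq:zero} with $q=2m$. Let $\mathcal M\subset\mathcal B^\natural$ be the cyclic subspace spanned by the homogeneous tensors whose tuple of degrees lies in $\mathcal N_{\leq4m}$. Recording that tuple defines a map of cyclic vector spaces
\[
\rho\colon\mathcal M\to\C\mathcal N_{\leq4m}\otimes\mathcal M,\qquad(\epsilon\otimes1)\rho=1.
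\]
Hence $\mathbf u^m\otimes1_{\mathcal M}=(\mathbf u^m\epsilon\otimes1)\rho=0$. That is, $S^m=0$ on $HC_\bullet(\mathcal M)$.

The standard cycle representing $\ch_{n+2m}(x)$ consists of tensors with at most $n+2m+1$ factors, each with degree in $\Sigma$. If $2m>n$, its component at $[\gamma]$ is a cycle of $\mathcal M$. Since $\ch_n(x)=S^m\ch_{n+2m}(x)$, the theorem follows.
\end{proof}

\section{Evaluation of the index pairing}\label{s5}

We return to the notation of Section \ref{s3}. Let $\HL_i$ be the inverse limit of the groups $HC_{i+2j}$ under $S$. In $\HL_i(J)$ we regard $J$ as an algebra over $\C$, with algebraic tensor products.

\begin{theorem}[Fixed Point Formula]\label{fixed}
Let $\gamma$ have finite order, and let $a=(a_n)\in\HL_i(J)$. Then $\chi_\gamma(a_n)$ is the part of degree at most $n$ of
\[
\T_\gamma\cap\ch_\gamma(\sigma a).
\]
\end{theorem}

\begin{proof}
We first show that, modulo any power of $\hbar$, the class $a$ comes from the unit section. This is a form of Goodwillie's rigidity theorem \cite{Go}.

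Form the twisted complex of $\mathcal W$ over $\C$, so that the $k$-th tensor factor has its own variable $\hbar_k$. Let $\mathcal C^{(w)}$ be its quotient by the monomials of total degree at least $w$ in the $\hbar_k$. Setting all $\hbar_k=\hbar$ gives a map $\mathcal C^{(w)}\to\mathcal C/\hbar^w$. Lemma \ref{cross} and the jet map send $a$ to compatible classes $a^{(w)}\in\HL_i(\E_\bullet(\mathcal C^{(w)}))$. We claim that the unit section induces an isomorphism
\begin{equation}\label{eq:rigid}
\mathbf 1\colon\HL_i(\E_\bullet(\C))\longrightarrow\HL_i(\E_\bullet(\mathcal C^{(w)})).
\end{equation}

Filter $\mathcal C^{(w)}$ by total degree in the $\hbar_k$. By Remark \ref{hkr}, the flat equivariant map $HKR$ is a fibrewise homotopy equivalence from the $l$-th graded piece to the formal forms of weight $l$ in $\hbar$ and $d\hbar$. On these forms $b=0$, and $B$ is the de Rham differential. As in Lemma \ref{line}, $HKR$ induces a quasi-isomorphism on $\E_\bullet$.

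These de Rham complexes are bounded. They are exact for $l>0$, and exact modulo constants for $l=0$. Truncation gives a bounded exact complex a finite filtration, with quotients of the form $B\colon\mathcal L\xrightarrow{\sim}\mathcal L'$. Here $\mathcal L$ and $\mathcal L'$ are flat equivariant bundles. So the cone of the unit map becomes negligible after applying $\E_\bullet$, in the sense of Lemma \ref{negl}. This proves \eqref{eq:rigid}.

Thus $a^{(w)}=\mathbf 1(y)$ for a unique class $y$, independent of $w$. To find $y$, take $w=1$ and apply $HKR$. We land in $\Omega_c(X;\hat\Omega)$ with differential $D+u\hat d$. Now $D+\hat d$ is the de Rham differential of the formal neighbourhood of the diagonal in $X\times X$. So restriction to the diagonal, multiplied by $u^{-k}$ on $\hat\Omega^k$, is an equivariant chain map to $(\Omega_c(X)[u^{\pm1}],d)$. It is a left inverse of the unit map, and it sends the jet of a $k$-form $\eta$ to $u^{-k}\eta$. By the definition in Appendix \ref{app:cross}, $y=\ch_\gamma(\sigma a)$.

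It follows that $a_n-\mathbf 1(y_n)$ vanishes in $HC_n(\E_\bullet(\mathcal C/\hbar^w))$. So it lies in $\hbar^wHC_n(\E_\bullet(\mathcal C))$ for every $w$. Since $\chi_\gamma$ has bounded denominators, $\chi_\gamma(a_n)=\chi_\gamma(\mathbf 1(y_n))$.

Finally, the unit map $\E_\bullet(\C)\to\E_\bullet(\mathcal Q)$ is the cap product with the cycle $1$. By \eqref{eq:unit}, after inverting $\hbar$ it is $\C[u]$-linearly homotopic to the cap product with $\sum c_ju^{d-j}\nu$. Proposition \ref{unit} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Part (1) is Theorem \ref{vanish} for $\mathcal B=J$. Part (2) is Proposition \ref{classify} together with Theorem \ref{fixed} for $a=\ch(x)$. The cycle $\ch_n(x)$ meets only finitely many conjugacy classes, and summing over them gives \eqref{eq:main}.
\end{proof}

\begin{example}\label{ex:GKN}
Omit $Z$ from the complexes of Section \ref{s3} and integrate over $X$. We obtain a morphism $\widehat C(\Ac,\gamma)\to\C\LH$ in the derived category of $Z$-equivariant mixed complexes. Its source lies in degrees $\geq0$ and its target in degree $0$. So it is given by a $Z$-invariant twisted trace $\Tr_\gamma$. For $\xi\in H^k(Z)$, the cocycle $\tau_{\gamma,\xi}$ applies $\Tr_\gamma$ to the coefficients of $C_\bullet(Z;\widehat C(\Ac,\gamma))$ and then evaluates $\xi$.

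For $\gamma=e$ this is the construction of $\Tr_\xi$ in \cite[Section 5]{GKN}. The normalizations of the trace agree. Indeed, our construction is local, so in Moyal coordinates $\Tr_e f$ is a universal constant times $\int f\omega^d$. On a torus with the Moyal product, Proposition \ref{unit} gives $\Tr_e1=(i\hbar)^{-d}\int\omega^d/d!$. Since $\T_e=\hat A_\Gamma e^{\theta_\Gamma}$ and $\ch_e$ is the transpose of Connes' map $\Phi$, we recover the formula of \cite{GKN}.
\end{example}

\begin{example}
Let $\pi$ represent $\Gamma$ by bounded invertible operators on a Hilbert space. Suppose that they normalize a unital algebra $\Psi$ of bounded operators, and let $I\subset\Psi$ be the ideal of trace class operators. If $P\in\Psi\rtimes\Gamma$ is invertible modulo $I\rtimes\Gamma$, it has an index class in $K_0(I\rtimes\Gamma)$. The Fredholm index of the corresponding operator is the sum, over $[\gamma]$, of the values on this class of the traces
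\[
\sum_gK_g\,g\longmapsto\sum_{g\in[\gamma]}\Tr(K_g\pi(g)).
\]
By Theorem \ref{vanish}, only the classes of finite order contribute. So the reduction of the index to torsion elements, obtained in \cite{SS} under a hypothesis on $\Gamma$, holds for every discrete group.
\end{example}

\appendix
\section{Cyclic complexes}

A general reference is \cite{Lo}.

\subsection{Mixed complexes}
For a mixed complex $(C,b,B)$, the cyclic homology $HC_\bullet(C)$ is the homology of $(C[u^{\pm1}]/uC[u],b+uB)$. Here $u$ has homological degree $-2$, and $S$ is multiplication by $u$. A quasi-isomorphism of mixed complexes is a quasi-isomorphism for $b$. We put $\HL_i=\varprojlim_SHC_{i+2j}$.

The Chern character takes values in $\HL_i$, with components $\ch_n$. For an idempotent $p$ and an invertible matrix $g$ it is given by
\[
\tr p+\sum_{k\geq1}(-u)^k\frac{(2k)!}{k!}\tr\big((p-\tfrac12)\otimes p^{\otimes2k}\big),\qquad
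\sum_{k\geq0}(-u)^kk!\,\tr(g^{-1}\otimes g)^{\otimes(k+1)}.
\]

Call $C$ \emph{negligible} if some power of $S$ vanishes on $HC_\bullet(C)$.

\begin{lemma}\label{negl}
Negligible complexes are closed under extensions. A morphism with negligible cone induces an isomorphism on $\HL$. If $C=C'\oplus C''$ as a complex for $b$, and $B$ maps $C'$ isomorphically onto $C''$, then $C$ is negligible.
\end{lemma}

\begin{proof}
The first claim follows from the long exact sequence. In the second, the kernel and cokernel on $HC$ are killed by a power of $S$, so the two towers are pro-isomorphic. In the third, $HC(C)$ is represented by cycles in $C'u^0$, so $S=0$.
\end{proof}

\subsection{Crossed products}\label{app:cross}
Let $\gamma$ be an automorphism of finite order of a unital algebra $A$. The coinvariants $(A^{\otimes(n+1)})_{\langle\gamma\rangle}$ form a cyclic module, with
\[
t(a_0\otimes\dots\otimes a_n)=\gamma^{-1}(a_n)\otimes a_0\otimes\dots\otimes a_{n-1},\qquad d_n=d_0t,
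\]
and the usual remaining faces and degeneracies. Its normalized mixed complex is $C(A,\gamma)$. For an algebra without unit we adjoin one and take the kernel of the augmentation. A hat denotes completion as in Definition \ref{def:cocycle}.

\begin{lemma}[compare \cite{Ni,BN}]\label{cross}
Let $\gamma\in\Gamma$ have finite order and centralizer $Z$. For a unital $\Gamma$-algebra $A$ there is a natural chain of quasi-isomorphisms
\[
C(A\rtimes\Gamma)_{[\gamma]}\simeq C_\bullet(Z;C(A,\gamma)).
\]
For algebras without unit it gives a natural morphism from left to right in the derived category. This morphism is an isomorphism for the completed complexes of $\Ac$.
\end{lemma}

\begin{proof}
Let $\tilde A_n=(A^{\otimes(n+1)}\otimes\C\Gamma^{n+1})_{\langle\gamma\rangle}$, with the diagonal cyclic structure. On the second factor, faces omit an entry and $t(h_0,\dots,h_n)=(\gamma^{-1}h_n,h_0,\dots,h_{n-1})$. Each $\tilde A_n$ is a projective $\C Z$-module. The map
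\[
(a_0\otimes\dots\otimes a_n;h_0,\dots,h_n)\mapsto h_n^{-1}\gamma a_0h_0\otimes h_0^{-1}a_1h_1\otimes\dots\otimes h_{n-1}^{-1}a_nh_n
\]
identifies the $Z$-coinvariants of $\tilde A$ with the summand of $(A\rtimes\Gamma)^\natural$ at $[\gamma]$. Forgetting the $h_k$ is a quasi-isomorphism, by the Eilenberg--Zilber theorem and the contractibility of $\Gamma^{\bullet+1}$. So $C_\bullet(Z;C(\tilde A))$ maps quasi-isomorphically to both sides.

Without a unit, apply this to $A^+$ and to the scalars, and take kernels. Then precompose with
\[
C(A\rtimes\Gamma)\longrightarrow\ker\big(C(A^+\rtimes\Gamma)\to C(\C\Gamma)\big).
\]
All these maps extend to the completed complexes of $\Ac$, where it suffices to check the claim modulo $\hbar$. There the last map is a quasi-isomorphism by excision \cite{Wo}. The hypothesis of excision, acyclicity of the bar complex, holds because every compactly supported chain has a local unit.
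\end{proof}

To define $\ch_\gamma$ on $\HL_i(C_c^\infty(M)\rtimes\Gamma)$, apply Lemma \ref{cross} and then $HKR$. This leads to the mixed complex $C_\bullet(Z;(\Omega_c^\bullet(M^\gamma),0,d))$. Next multiply $k$-forms by $u^{-k}$. This is defined on $\HL$, because $k$ is bounded and $S$ is invertible there. The result lies in
\[
\HL_i(\E_\bullet(\C))=\prod_{k\equiv i\ (2)}H_k^Z(M^\gamma).
\]
On $K$-theory, $\ch_\gamma$ is the composite of this map with the Chern character.

\end{document}
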